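\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\B}{\mathcal B}
\newcommand{\ui}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\wh}{\widehat}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\DeclareMathOperator{\Tr}{Tr}
\allowdisplaybreaks

\begin{document}

\title[Landau--Lifshitz limit for the quantum Heisenberg chain]{Landau--Lifshitz Limit for the Quantum Heisenberg Chain in Thermal Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
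We prove that the real-time dynamics of the quantum Heisenberg ferromagnetic chain in its Gibbs state converges, as the temperature tends to zero, to the classical Landau--Lifshitz flow with Brownian initial data. The spin is fixed and arbitrary, and the convergence covers all multi-time correlations of the magnetization, in any operator order. In particular, the dynamic structure factor has a scaling limit, which is classical and independent of the spin.
\end{abstract}

\maketitle

\section{Introduction}

The ferromagnetic Heisenberg chain consists of quantum spins $\mathbf S_n$, $n\in\Z$, of a fixed size $S\in\{\frac12,1,\frac32,\dots\}$, coupled by the Hamiltonian
\begin{equation}\label{H}\tag{H}
H=\sum_n h_{n,n+1},\qquad h_{nk}:=S^2-\mathbf S_n\cdot\mathbf S_k\geq0\quad(n\neq k).
\end{equation}
Its classical continuum counterpart is the Landau--Lifshitz equation
\begin{equation}\label{LL}\tag{LL}
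\partial_t m=m\times\partial_x^2m=\partial_x(m\times\partial_x m),\qquad m:\R\times\R\to\Sph .
\end{equation}

There is good reason to expect \eqref{LL} to govern the quantum chain at low temperature, even when $S=\frac12$. At inverse temperature $\beta$, the correlation length should be
\[
\ell:=\beta S^2,
\]
whereas the thermal wavelength of a magnon is only of order $\sqrt\beta$. Modes with wavelength comparable to $\ell$ are therefore highly occupied. This is the basis of the classical scaling theory for static quantities due to Takahashi, Nakamura, and Sachdev \cite{TNS}; see also \cite{RS}. The dynamic scaling hypothesis \cite{HH} predicts that time-dependent correlations also have a limit, on time scales of order $\ell^2$. Approximations to this limit have been computed by modified spin-wave theory \cite{Tak} and by renormalization group methods \cite{TK}. No small parameter survives on these scales, because the magnetization turns through an angle of order one across a correlation length.

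In this paper we prove that the limit exists and we identify it. We know of no earlier rigorous result on this scaling limit. The derivations of Landau--Lifshitz equations from quantum dynamics in \cite{FKL,MPS} require mean-field interactions or $S\to\infty$. For the chain \eqref{H} at fixed spin, Napi\'orkowski and Seiringer \cite{NS} determined the free energy to leading order, and the recent paper \cite{KNPP} justifies the non-interacting spin-wave approximation for the dynamics of low-energy wave packets. The limit found here is nonlinear.

Part of the problem is to make sense of the limiting dynamics. The Gibbs measure for \eqref{LL} is Brownian motion on the sphere. The construction of a flow for such data was posed by Angelopoulos, Killip, and Visan \cite{AKV}, who solved the analogous problem for an integrable classical chain. Formally, it corresponds to the focusing cubic Schr\"odinger equation with white noise data on the line. A recent preprint of Deya \cite{Deya} constructs a white noise flow for the renormalized defocusing equation on the circle, as a limit of Galerkin truncations and without a uniqueness class. We need a uniqueness theorem for \eqref{LL} on the line, and we will prove one.

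To formulate our results, let $\B$ be the unit ball of $L^\infty(\R;\R^3)$ with the weak-$*$ topology. A \emph{test function} is an element $\varphi$ of $C^\infty_c(\R;\R^3)$, and $m(\varphi):=\int\varphi\cdot m\,dx$. Let $\mu$ be the law on $\B$ of two-sided stationary Brownian motion on $\Sph$, with generator $\frac12\Delta$. For $\mu$-almost every $m$, the spin current is defined by the It\^o integral:
\begin{equation}\label{J def}
X(x):=\int_0^x m\times dm,\qquad J(\varphi):=\int\varphi\cdot dX=-\int\varphi'\cdot X\,dx .
\end{equation}
An \emph{admissible solution} of \eqref{LL} is a random continuous path $t\mapsto m(t)\in\B$, defined on an interval containing $0$, with two properties. First, there is a constant $C$ such that the law of each $m(t)$ is at most $C\mu$. Second, for every test function $\varphi$, almost surely
\begin{equation}\label{weak}
m(t)(\varphi)=m(0)(\varphi)-\int_0^tJ(\varphi')[m(t')]\,dt'\qtq{for all}t .
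\end{equation}

\begin{theorem}\label{T:flow}
There is a Borel map $m\mapsto(\Phi_tm)_{t\in\R}$ such that, under $\mu$, the path $t\mapsto\Phi_tm$ is an admissible solution with initial value $m$. Each $\Phi_t$ preserves $\mu$, and $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ almost everywhere. Every admissible solution satisfies $m(t)=\Phi_tm(0)$ almost surely.
\end{theorem}

On the quantum side, let $\av{\cdot}_\beta$ be the unique Gibbs (KMS) state of the infinite chain. We put $s_n:=\mathbf S_n/S$ and measure time in units of $\ell^2/S$, so that
\[
A(t):=e^{\ui t\ell^2H/S}Ae^{-\ui t\ell^2H/S}.
\]
The magnetization field is
\[
\wh m(\varphi):=\tfrac1\ell\sum_n\varphi(\tfrac n\ell)\cdot s_n,\qquad \wh m(t,\varphi):=\wh m(\varphi)(t).
\]
Writing $\E$ for expectation under $\mu$, we can now state our main result.

\begin{theorem}\label{T:main}
Fix $S$. For all $p\geq1$, all times $t_1,\dots,t_p\in\R$, and all test functions $\varphi_1,\dots,\varphi_p$,
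\begin{equation}\label{E:main}
\lim_{\beta\to\infty}\bigl\langle\wh m(t_1,\varphi_1)\cdots\wh m(t_p,\varphi_p)\bigr\rangle_\beta=\E\prod_{j=1}^p(\Phi_{t_j}m)(\varphi_j).
\end{equation}
\end{theorem}

The times are not assumed to be ordered. Thus \eqref{E:main} includes out-of-time-order correlators, and it shows that the magnetizations at different times commute in mean square in the limit.

The dynamic structure factors are the positive measures $\Sigma_\beta$ on $[-\pi\ell,\pi\ell)\times\R$ and $\Sigma$ on $\R^2$ determined by
\[
\av{s_n(t)\cdot s_0}_\beta=\int e^{\ui(kn/\ell-\omega t)}\,d\Sigma_\beta,\qquad \E\bigl[(\Phi_tm)(x)\cdot m(0)\bigr]=\int e^{\ui(kx-\omega t)}\,d\Sigma .
\]

\begin{corollary}\label{C:main}
As $\beta\to\infty$, $\int f\,d\Sigma_\beta\to\int f\,d\Sigma$ for all $f\in C_c(\R^2)$. Moreover, the linear response function satisfies
\begin{equation}\label{response}
S\ell\,\bigl\langle\ui[\wh m(t,\varphi),\wh m(\psi)]\bigr\rangle_\beta\to-\tfrac d{dt}\,\E\bigl[(\Phi_tm)(\varphi)\,m(\psi)\bigr].
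\end{equation}
\end{corollary}

Some spatial averaging is necessary in these statements. Indeed, $\Sigma_\beta$ has mass $1+\frac1S$ while $\Sigma$ has mass one, so the zero-point fluctuations escape to infinity. Our method gives no rate of convergence.

\subsection{Outline of the proof}
We extract subsequential limits and identify them by a uniqueness theorem, after first using a conserved quantity to suppress the excitations for which the continuum description fails. A scheme of this type was used for the Ablowitz--Ladik lattice in \cite{KOVW}. Here, integrability is used only for \eqref{LL} and never for the chain.

Sections~\ref{S:energy} and~\ref{S:static} treat equal times. We average the spins over blocks of length $L\approx K\sqrt\beta$ and prove an operator version of the identity $\partial_xm=(m\times\partial_xm)\times m$. Its error is cubic in the deviations between spins. An entropy argument shows that this error is negligible for each fixed $K$. The KMS condition then serves as an integration by parts formula for the current, with error $O(1/K)$. Together they give closed equations for the correlation functions, which are those of Brownian motion.

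Section~\ref{S:unique} proves Theorem~\ref{T:flow}. Two solutions with the same data give two fundamental solutions of the Lax system. Their quotient is entire in the spectral parameter and unitary on the real axis. The one-time marginals alone control its growth, and the Phragm\'en--Lindel\"of principle forces it to be the identity.

In Section~\ref{S:conv} we pass to the limit in the dynamics. The KMS condition determines both the Duhamel norm of the quantum current and its pairing with functions of the magnetization. These match the corresponding quantities for \eqref{J def}, which identifies the current. The remaining obstacle is that operators at different times are not known to commute, so there is no path measure to work with. However, \emph{two}-time correlations do define a nonnegative solution of the classical Liouville equation. Uniqueness for that equation yields strong convergence, from which all higher correlations follow.

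\section{Preliminaries}

We write $A\ls B$ for $A\leq CB$, also when $A$ and $B$ are self-adjoint operators. Constants may depend on $S$ and on the test functions, polynomials, and time intervals under consideration. They do not depend on $\beta$ or on $K$. The symbol $o(\cdot)$ refers to $\beta\to\infty$ with $K$ fixed. Operator-valued $O(\cdot)$ terms are measured in operator norm.

For an interval $I\subset\Z$, let $H_I$ be the sum of $h_{n,n+1}$ over the bonds in $I$, and let $\mathsf p(\beta):=\lim|I|^{-1}\log\Tr e^{-\beta H_I}\geq0$ be the pressure. We use the following standard facts; see \cite{Araki} and \cite[\S6.2]{BR}. The state $\av\cdot_\beta$ is invariant under translations and rotations. It is the limit of the Gibbs states of the open chains on $[-N,N]$, whose dynamics converge in norm on local observables. If $\mathsf e$ and $\mathsf s$ are its energy and entropy per site, then
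\begin{equation}\label{variational}
\mathsf p(\beta)=\mathsf s-\beta\mathsf e\qtq{and}\mathsf p(\tfrac\beta2)\geq\mathsf s-\tfrac\beta2\mathsf e .
\end{equation}
Its restriction to $I$ has entropy at least $|I|\mathsf s$.

\begin{theorem}[\cite{NS}]\label{T:NS}
For each $S$, we have $\mathsf p(\beta)=(1+o(1))\mathsf p_0(\beta)$, where
\[
\mathsf p_0(\beta):=-\tfrac1\pi\int_0^\infty\log\bigl(1-e^{-\beta Sk^2}\bigr)\,dk=\zeta(\tfrac32)(4\pi\beta S)^{-1/2}.
\]
\end{theorem}

Together with \eqref{variational}, this gives
\begin{equation}\label{energy}
\av{h_{n,n+1}}_\beta\ls\beta^{-3/2}.
\end{equation}

We realize each spin on the symmetric subspace of $2S$ qubits. Then $s_n$ is the average of the Pauli vectors $\sigma_a$ over the qubits $a$ at site $n$. Let $P_{ab}:=\frac14(1-\sigma_a\cdot\sigma_b)$ be the singlet projection, so that $1-2P_{ab}$ swaps $a$ and $b$. Then $h_{nk}$ is the sum of $P_{ab}$ over $a$ at site $n$ and $b$ at site $k$. We define
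\[
C_I:=\sum_{n<k,\ n,k\in I}h_{nk}.
\]
On the physical space, $C_I$ equals the sum of $P_{ab}$ over all pairs of qubits in $I$, since pairs at the same site contribute zero. This sum commutes with every such $P_{ab}$, and hence with $H_I$. The next lemma is well known; compare \cite{CGS}.

\begin{lemma}\label{L:path}
For distinct qubits $a_0,\dots,a_r$,
\begin{equation}\label{path}
P_{a_0a_r}\leq4r\sum_{i=1}^rP_{a_{i-1}a_i}.
\end{equation}
Consequently, $h_{nk}\ls|I|H_I$ for distinct $n,k\in I$, and $C_I\ls|I|^3H_I$. An eigenvector of $H_I$ with total spin $S|I|-r$ has energy $\gtrsim r|I|^{-2}$.
\end{lemma}

\begin{proof}
The swap of $a_0$ and $a_r$ is a product of the swaps along the path, each used at most twice. Hence $\|P_{a_0a_r}\xi\|\leq2\sum\|P_{a_{i-1}a_i}\xi\|$, which gives \eqref{path} and the two bounds after it. On total spin $S|I|-r$, we have $C_I=\frac12r(2S|I|+1-r)\geq\frac12rS|I|$. This gives the last claim.
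\end{proof}

Next, consider a finite open chain, with $\rho:=e^{-\beta H}/\Tr e^{-\beta H}$ and $\av A:=\Tr\rho A$. We set
\begin{gather*}
\|A\|_2:=\av{A^*A}^{1/2},\qquad |A|_\rho:=\|[\rho^{1/2},A]\|_{\mathrm{HS}},\\
(A,B)_\theta:=\Tr(\rho^{1-\theta}A^*\rho^\theta B),\qquad(A,B):=\int_0^1(A,B)_\theta\,d\theta .
\end{gather*}
The last of these is the Duhamel inner product (see \cite{DLS}), and $\frac12|A|_\rho^2$ is the Wigner--Yanase skew information. All four are invariant under the time evolution. Moreover, $|A^*|_\rho=|A|_\rho$ and
\begin{equation}\label{Leibniz}
\|AB\|_2\leq\|A\|\|B\|_2,\qquad|AB|_\rho\leq|A|_\rho\|B\|+\|A\||B|_\rho .
\end{equation}

\begin{lemma}\label{L:Duhamel}
We have $0\leq(A,A)\leq\|A\|^2$ and
\begin{equation}\label{KMS}
(A,\ui[H,B])=\beta^{-1}\av{\ui[A^*,B]}.
\end{equation}
If $B$ is self-adjoint and $0\leq\theta\leq1$, then
\begin{equation}\label{pairings}
|B|_\rho\leq\beta\|[H,B]\|_2\qtq{and}\bigl|(A,B)_\theta-\av{A^*B}\bigr|\leq2|A|_\rho\|B\|_2 .
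\end{equation}
\end{lemma}

\begin{proof}
In an eigenbasis, with energies $E_i$ and Gibbs weights $\rho_i$, we have $(A,B)_\theta=\sum\rho_i^{1-\theta}\rho_j^\theta\,\overline{A_{ji}}B_{ji}$. The integral of $\rho_i^{1-\theta}\rho_j^\theta$ over $\theta$ is at most $\frac12(\rho_i+\rho_j)$, and its product with $\beta(E_j-E_i)$ is $\rho_i-\rho_j$. This proves the first two claims. The bounds \eqref{pairings} follow from Cauchy--Schwarz and
\begin{gather*}
|\sqrt{\rho_i}-\sqrt{\rho_j}|^2\leq\tfrac14\beta^2|E_i-E_j|^2(\rho_i+\rho_j),\\
|\rho_i^{1-\theta}\rho_j^\theta-\rho_i|\leq|\sqrt{\rho_i}-\sqrt{\rho_j}|(\sqrt{\rho_i}+\sqrt{\rho_j}).\qedhere
\end{gather*}
\end{proof}

The microscopic current $j_n:=s_n\times s_{n+1}$ satisfies
\begin{equation}\label{continuity}
\ui[H,s_n]=S(j_n-j_{n-1}),
\end{equation}
with no current beyond the ends of the chain. For $e\in\R^3$, let $D_{n,e}:=\ui[\sum_{k>n}e\cdot\mathbf S_k,\,\cdot\,]$. This derivation sends $s_k$ to $e\times s_k$ for $k>n$ and annihilates the other spins. By \eqref{continuity}, $\ui[H,\sum_{k>n}e\cdot\mathbf S_k]=-S^2e\cdot j_n$. Hence \eqref{KMS} gives the exact identity
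\begin{equation}\label{qIBP}
(A,e\cdot j_n)=\ell^{-1}\av{D_{n,e}A^*}.
\end{equation}

Finally, we record some properties of $\mu$. We have $dm=dY-m\,dx$, where $dY$ is a martingale differential with $m\cdot dY=0$ and covariation $(1-m\otimes m)\,dx$. Thus $dX=m\times dY$ and
\begin{equation}\label{isometry}
\E J(\varphi)^2=\tfrac23\int|\varphi|^2\,dx .
\end{equation}
By a \emph{polynomial} on $\B$ we mean a real polynomial $F$ in finitely many variables $m(\varphi_i)$. We write $F_i$ for its partial derivatives. By Stone--Weierstrass, polynomials are dense in $L^q(\mu)$ for $q<\infty$. Let $D_\varphi$ be the derivation on polynomials with
\[
D_\varphi\,m(\psi)=m(\psi\times\Theta),\qtq{where}\Theta(x):=\int_{-\infty}^x\varphi .
\]
On $(\R^3)^{\otimes p}$, let $\Gamma_\alpha^{(i)}$ act as $e_\alpha\times{}$ in the $i$th factor, and set
\[
\Omega_j:=\tfrac12\sum_{\alpha=1}^3\Bigl(\sum_{i\geq j}\Gamma^{(i)}_\alpha\Bigr)^2,\qquad\Omega_{p+1}:=0 .
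\]
These Casimir matrices commute with each other and with the diagonal action of $SO(3)$.

\begin{lemma}\label{L:BM}
Let $W_0$ be the average of $v^{\otimes p}$ over $v\in\Sph$. For $x_1\leq\dots\leq x_p$,
\begin{equation}\label{W}
W(x):=\E\bigl[m(x_1)\otimes\dots\otimes m(x_p)\bigr]=\exp\Bigl\{\sum_{j=2}^p(x_j-x_{j-1})\Omega_j\Bigr\}W_0 .
\end{equation}
For every polynomial $F$ and test function $\varphi$,
\begin{equation}\label{cIBP}
\E[FJ(\varphi)]=\E[D_\varphi F].
\end{equation}
\end{lemma}

\begin{proof}
Write $m(x)=g(x)e_3$, where $g$ is stationary Brownian motion on $SO(3)$. The increments $g(x_{j-1})^{-1}g(x_j)$ are independent of each other and of $g(x_1)$, which is Haar distributed. The $j$th increment acts on the factors $i\geq j$, with mean $e^{(x_j-x_{j-1})\Omega_j}$. This gives \eqref{W}.

Now rotate each $m(x)$ by $\exp(\eps\,\Theta(x)\times{})$. The result is Brownian motion with drift $a_\eps\times m$, where $a_\eps=\eps\varphi+O(\eps^2)$ is supported in $\operatorname{supp}\varphi$. By Girsanov's theorem, its density relative to $\mu$ is $\exp\{J(a_\eps)-\frac12\int|a_\eps\times m|^2\}$. Differentiating at $\eps=0$ gives \eqref{cIBP}.
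\end{proof}

\section{Energy Estimates}\label{S:energy}

The bound \eqref{energy} would allow a fixed fraction of the energy to be stored in rare domain walls of width $\sqrt\beta$. Our first goal is to exclude this. We begin with a finite-volume estimate, whose proof adapts the comparison with free bosons from \cite{NS}.

\begin{lemma}\label{L:box}
Let $\Lambda$ be an interval of $M:=\lfloor\beta^{0.55}\rfloor$ sites, and let $E_*:=\beta^{-0.9}$. Then
\[
\Tr\bigl[e^{-\beta H_\Lambda/2}\,1(H_\Lambda>E_*)\bigr]=o(1)\qtq{and}\log\Tr e^{-\beta H_\Lambda}\leq(1+o(1))M\mathsf p_0(\beta).
\]
\end{lemma}

\begin{proof}
An interval $I$ carries at most $(2S|I|+1)|I|^r$ states of total spin $S|I|-r$. If $|I|\leq\beta^{0.49}$, Lemma~\ref{L:path} therefore gives $\Tr e^{-\beta H_I/4}\leq\beta$ for large $\beta$. Cutting $\Lambda$ into such intervals and dropping the bonds between them, we find $\log\Tr e^{-\beta H_\Lambda/4}\ls\beta^{0.06}\log\beta$. Since $\beta E_*=\beta^{0.1}$, the first claim follows.

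Let $V_r$ be the subspace on which $H_\Lambda\leq E_*$ and exactly $r$ qubits point down. By Lemma~\ref{L:path}, each multiplet with energy at most $E_*$ meets some $V_r$ with $r\ls M^2E_*\leq\beta^{0.2}$. Multiplets have dimension $O(M)$, and $\log\beta=o(M\mathsf p_0)$. So it suffices to prove, uniformly for these $r$, that
\begin{equation}\label{sector}
\log\Tr_{V_r}e^{-\beta H_\Lambda}\leq(1+o(1))M\mathsf p_0(\beta).
\end{equation}

Let $\xi\in V_r$ be a unit vector and put $\mathsf n_a:=\frac12(1-\sigma_a^3)$. For distinct qubits $a,b,c$, swapping $b$ and $c$ shows that
\[
\|\mathsf n_a\mathsf n_b\xi\|\leq\|\mathsf n_a\mathsf n_c\xi\|+2\|P_{bc}\mathsf n_a\xi\| .
\]
Join $b$ to $c$ by a path that avoids $a$ and has at most $M$ steps, each of length at most two. By \eqref{path}, $\|P_{bc}\mathsf n_a\xi\|^2\ls M\sum_{e\not\ni a}\av{\xi,\mathsf n_aP_e\xi}$, where $e$ runs over the pairs at distance at most two. The sum of all these $P_e$ is $\ls H_\Lambda$. Averaging over $c$ and summing over the pairs $a,b$ at distance at most one, we obtain
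\begin{equation}\label{close}
\sum_{a,b}\|\mathsf n_a\mathsf n_b\xi\|^2\ls r^2M^{-1}+rME_*\ls\beta^{-0.15}.
\end{equation}

Label the sites $1,\dots,M$. For $x_1<\dots<x_r$, let $f(x)$ be the coefficient in $\xi$ of the normalized state with one down qubit at each site $x_i$. This state is a superposition of $(2S)^r$ qubit configurations, and a down qubit can hop to an empty neighboring site in $2S$ ways. Keeping only these hops, we get
\[
\av{\xi,H_\Lambda\xi}\geq S\sum_{\{x,x'\}}|f(x)-f(x')|^2,
\]
where $x$ and $x'$ differ by one hop. Put $M':=M-r+1$. Define a symmetric function $g$ on $\{1,\dots,M'\}^r$ by $g(x_1,x_2-1,\dots,x_r-r+1)=f(x)$. Each edge of this cube corresponds to a pair $\{x,x'\}$, and each pair corresponds to at most $r!$ edges. Points with distinct coordinates correspond to those $x$ whose gaps are all at least two. Hence, by \eqref{close},
\[
\tfrac S{r!}\sum|\nabla g|^2\leq\av{\xi,H_\Lambda\xi}\qtq{and}\tfrac1{r!}\sum|g|^2\geq1-o(1).
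\]

The map $\xi\mapsto g$ is linear. By the min-max principle, the eigenvalues of $H_\Lambda$ on $V_r$ are at least $1-o(1)$ times those of $r$ free bosons with one-particle energies $4S\sin^2(\frac{\pi k}{2M'})$, $0\leq k<M'$. Thus, with $\beta'=(1-o(1))\beta$,
\[
\log\Tr_{V_r}e^{-\beta H_\Lambda}\leq-\sum_{k=1}^{M'-1}\log\bigl(1-e^{-4\beta'S\sin^2(\pi k/2M')}\bigr).
\]
The terms on the right decrease in $k$. Bounding the sum by the integral over $[0,M']$ gives \eqref{sector}.
\end{proof}

\begin{proposition}\label{P:walls}
Fix $K\geq1$ and let $L:=\lceil K\sqrt\beta\rceil$. If $|I|=6L$, then
\[
\av{H_IC_I}_\beta=o(L^3\beta^{-3/2}).
\]
\end{proposition}

\begin{proof}
Let $\Pi:=1(H_\Lambda>E_*)$. We apply the Gibbs variational inequality for the operator $\beta H_\Lambda-\frac\beta2H_\Lambda\Pi$ to the restriction of $\av\cdot_\beta$ to $\Lambda$. By \eqref{variational}, Lemma~\ref{L:box}, and Theorem~\ref{T:NS},
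\[
\tfrac\beta2\av{H_\Lambda\Pi}_\beta\leq M(\beta\mathsf e-\mathsf s)+\log\bigl(\Tr e^{-\beta H_\Lambda}+o(1)\bigr)\leq o(M\beta^{-1/2}).
\]

Let $Z:=L^{-2}\sum H_IC_I\geq0$, where the sum is over $\lfloor M/6L\rfloor$ disjoint translates of $I$ in $\Lambda$. Since $C_I\ls L^2$, we have $Z\ls H_\Lambda$. For a pair $e$ of qubits in $I$, we have $P_eC_I=P_eC_IP_e\leq P_eC_\Lambda$. Hence also $Z\leq L^{-2}H_\Lambda C_\Lambda\ls L^{-2}M^3H_\Lambda^2$. It follows that
\[
Z\leq2(1-\Pi)Z(1-\Pi)+2\Pi Z\Pi\ls\beta^{-1/4}H_\Lambda+H_\Lambda\Pi .
\]
Thus $\av Z_\beta=o(M\beta^{-3/2})$, and translation invariance completes the proof.
\end{proof}

From now on we work on the finite chain $[-N,N]$. We take $N=N(\beta)\geq2\beta^2$ so large that the expectations of all $h_{n,n+1}$ and $H_IC_I$ supported in $[-\beta^2,\beta^2]$ are within $\beta^{-2}$ of their infinite-volume values. We require the same of the expectation in \eqref{E:main} or \eqref{response} that is being computed. It then suffices to prove those limits for $\av\cdot$. All intervals below lie in $[-\beta^2,\beta^2]$, where \eqref{energy} and Proposition~\ref{P:walls} hold uniformly.

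\begin{lemma}\label{L:current}
Let $L\geq\sqrt\beta$. Let $\psi_n$ be real weights on the bonds of an interval of length $O(L)$, extended by zero, with $|\psi_n|+L|\psi_n-\psi_{n-1}|\ls1$. Then each component of $\sum\psi_nj_n$ satisfies
\[
\Bigl\|\sum\psi_nj_n^\alpha\Bigr\|_2\ls L\beta^{-3/4}.
\]
\end{lemma}

\begin{proof}
A direct computation shows that $\sigma_a\times\sigma_b+\ui(\sigma_b-\sigma_a)$ annihilates ${\uparrow\uparrow}$. By rotation covariance, it annihilates the kernel of $P_{ab}$. Therefore
\[
\|j_n^\alpha+\ui(s_{n+1}^\alpha-s_n^\alpha)\|_2\ls\av{h_{n,n+1}}^{1/2}\ls\beta^{-3/4}.
\]
It remains to bound $\Delta:=\sum\psi_n(s_{n+1}-s_n)=\sum c_ns_n$, where $\sum c_n=0$ and $|c_n|\ls L^{-1}$. By Lemma~\ref{L:path} and \eqref{energy},
\[
\av{\Delta\cdot\Delta}=\sum_{n,k}c_nc_k\av{s_n\cdot s_k-1}\ls L^{-1}+L^2\beta^{-3/2}\ls L^2\beta^{-3/2}.\qedhere
\]
\end{proof}

We call a real polynomial $\mathfrak c(v_1,v_2,v_3,v_4)$ in four vectors a \emph{cubic remainder} if it is affine in each vector, is antisymmetric in $(v_1,v_2)$, and is $O(\max|v_i-v_k|^3)$ on $(\Sph)^4$.

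\begin{lemma}\label{L:cubic}
Let $I_0,I_1,I_2$ be disjoint subintervals of an interval $I$ of length $6L$. Let $\psi_n=O(1)$ be real weights on the bonds of $I_0$, and let $w'_k,w''_l=O(L^{-1})$ be real weights on $I_1$ and $I_2$, respectively. Given a cubic remainder $\mathfrak c$, put
\[
R:=\sum_{n,k,l}\psi_nw'_kw''_l\,\mathfrak c(s_n,s_{n+1},s_k,s_l).
\]
Then for every self-adjoint $B$ supported outside $I$,
\[
|\av{BR}|\ls\|B\|\,\av{H_I}^{1/2}\av{H_IC_I}^{1/2}.
\]
\end{lemma}

\begin{proof}
Since $\mathfrak c$ is affine in each vector, $\mathfrak c(s_n,s_{n+1},s_k,s_l)$ is an average of operators $O=\mathfrak c(\sigma_a,\sigma_b,\sigma_c,\sigma_d)$, with one qubit from each of the four sites. Let $\Pi_r$ project these four qubits onto total spin $2-r$. We claim that
\begin{equation}\label{selection}
\Pi_rO\Pi_{r'}=0\qtq{when}r+r'\leq2 .
\end{equation}
Let $e_A$ be the basis vector whose down qubits form the set $A$, and let $S^-$ be the total lowering operator. Consider the product vector
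\[
\bigotimes_{i=1}^4\bigl({\uparrow}+(\zeta+z_i){\downarrow}\bigr)=e^{\zeta S^-}\sum_Az^Ae_A .
\]
Up to normalization, the expectation of $O$ in this vector is the value of $\mathfrak c$ at the four Bloch vectors. So it is $O(|z|^3)$ for each $\zeta\in\C$. It is also a polynomial in $\zeta,\bar\zeta,z,\bar z$. Comparing coefficients gives $\av{(S^-)^ie_A,O(S^-)^ke_{A'}}=0$ whenever $|A|+|A'|\leq2$. The span of the vectors $(S^-)^ie_A$ with $|A|=r$ contains the range of $\Pi_r$, so \eqref{selection} follows.

By antisymmetry, $O$ is off-diagonal with respect to $P_{ab}$, which commutes with each $\Pi_r$. The range of $\Pi_2$ is two-dimensional and is spanned by the products of singlets for any two of the three pairings. Hence $\Pi_2P_{ab}=P_{ab}P_{cd}$, and \eqref{selection} yields
\begin{equation}\label{O bound}
|\av{\xi,O\xi}|\ls\|P_{ab}\xi\|\|\Pi_2\xi\|+\|P_{ab}P_{cd}\xi\|\|\Pi_1\xi\| .
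\end{equation}

Write $\sum'$ for $L^{-2}$ times the sum over all the quadruples $(a,b,c,d)$ that occur. For each pair $e$ of qubits in $I$, the sum of $P_eP_{e'}$ over the pairs $e'$ disjoint from $e$ is at most $P_eC_IP_e=P_eC_I$. Also, $\Pi_1$ is bounded by a multiple of the sum of the six singlet projections, so $\Pi_1\ls LH_I$. Therefore
\[
{\sum}'P_{ab}\ls H_I,\qquad{\sum}'P_{ab}P_{cd}\ls L^{-2}H_IC_I,\qquad{\sum}'\Pi_1\ls L^2H_I .
\]
To bound $\sum'\Pi_2$, we may assume by symmetry that $I_1$ lies to the left of $I_0$ and that $I_2$ does not lie between them. A monotone path from $c$ to $a$ then avoids $b$ and $d$. By \eqref{path},
\[
\Pi_2\ls P_{ab}P_{cd}+P_{ac}P_{bd}\ls P_{ab}P_{cd}+L\sum_eP_eP_{bd},
\]
where $e$ runs over the nearest-neighbor pairs in $I$ that are disjoint from $\{b,d\}$. Summing gives $\sum'\Pi_2\ls H_IC_I$.

From \eqref{O bound} and Cauchy--Schwarz, we conclude that $|\omega(R)|\ls\omega(H_I)^{1/2}\omega(H_IC_I)^{1/2}$ for every positive functional $\omega$ on the observables in $I$. We apply this to $\omega=\av{B_\pm\,\cdot\,}$, where $B_\pm$ are the positive and negative parts of $B$.
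\end{proof}

\section{Equal-Time Correlations}\label{S:static}

Given a polynomial $F$, let $\wh F$ be the self-adjoint operator obtained by substituting $\wh m(\varphi_i)$ for $m(\varphi_i)$ and symmetrizing each monomial. Since $[\wh m(\varphi),\wh m(\psi)]=O(\ell^{-1})$, we have
\begin{equation}\label{product}
\wh F=O(1)\qtq{and}\wh F\wh G=\wh{FG}+O(\ell^{-1}).
\end{equation}
This section proves the equal-time case of Theorem~\ref{T:main}.

\begin{proposition}\label{P:static}
For every polynomial $F$, we have $\av{\wh F}\to\E F$.
\end{proposition}

\begin{proof}
Fix $K\geq1$. Let $L:=\lceil K\sqrt\beta\rceil$ and $\delta:=L/\ell$, so that $\delta$ is comparable to $K\beta^{-1/2}$. Take a nonnegative, nonzero $\chi\in C_c^\infty((0,1))$. Let $w_k$ be proportional to $\chi(k/L)$, with $\sum w_k=1$, and define the block spins
\[
u(n):=\sum_kw_{k-n}s_k .
\]
Their components are bounded and commute up to $O(L^{-1})$. Disjoint blocks commute exactly.

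By \eqref{continuity}, $\ui L^2[H,u(n)]$ is a current of the type treated in Lemma~\ref{L:current}. So \eqref{pairings} gives, componentwise,
\begin{equation}\label{u slow}
|u(n)|_\rho\ls\beta^{1/4}L^{-1}.
\end{equation}
If $|n-n'|\ls L$, then up to $O(L^{-1})$ the operator $1-u(n)\cdot u(n')$ is nonnegative and bounded, with expectation $O(L^2\beta^{-3/2})$. Hence
\begin{equation}\label{aligned}
\|1-u(n)\cdot u(n')\|_2+\|u(n)-u(n')\|_2=o(1)\qtq{for}|n-n'|\ls L .
\end{equation}

Consider tuples $\mathbf n=(n_1,\dots,n_p)$ with $|n_j|\ls\ell$ and $n_{j+1}-n_j\geq10L$. We will prove that, uniformly over such tuples,
\begin{equation}\label{W goal}
W_\beta(\mathbf n):=\av{u(n_1)\otimes\dots\otimes u(n_p)}=W(\mathbf n/\ell)+O(K^{-1})+o(1).
\end{equation}
This implies the proposition. Indeed, $\wh m(\varphi)=\ell^{-1}\sum\varphi(n/\ell)\cdot u(n)+O(\delta)$. In a product of $p$ such sums, the tuples with two entries closer than $10L$ contribute $O(\delta)$. The others can be put in increasing order. We then send $\beta\to\infty$ and afterwards $K\to\infty$.

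Suppose first that $n_p-n_1\ls L$. By \eqref{aligned}, we may replace every $u(n_j)$ by $u(n_1)$. By rotation invariance, we may then average the resulting monomial over $SO(3)$. Up to $O(L^{-1})$, this produces a polynomial in $u(n_1)\cdot u(n_1)$. Using \eqref{aligned} again, we get
\begin{equation}\label{diagonal}
W_\beta(\mathbf n)=W_0+o(1)\qtq{when}n_p-n_1\ls L .
\end{equation}

Next, we compute the effect of moving $n_j$ to $n_j+L$. Put $u_k:=u(n_j+kL)$. The blocks $u_{-1},\dots,u_4$ are disjoint and lie in an interval $I$ of length $6L$, which meets none of the blocks $u(n_i)$, $i\neq j$. We have
\[
u_1-u_0=\sum\psi_n(s_{n+1}-s_n),\qtq{where}0\leq\psi_n\leq1\qtq{and}\sum\psi_n=L .
\]
These weights satisfy the hypotheses of Lemma~\ref{L:current}, and their bonds lie strictly between the blocks $u_{-1}$ and $u_2$. Define
\begin{gather*}
\mathcal J:=\sum\psi_nj_n,\qquad\bar u:=\tfrac12(u_{-1}+u_2),\\
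q_k:=\tfrac12\bigl(u_{k-1}\cdot u_k+u_k\cdot u_{k+1}-u_{k-1}\cdot u_{k+1}-1\bigr).
\end{gather*}
Then $(u_1-u_0)\cdot\bar u=q_1-q_0$, and so
\begin{equation}\label{increment}
(u_1-q_1u_4)-(u_0-q_0u_3)=\mathcal J\times\bar u-R_1-R_2,
\end{equation}
where
\[
R_1:=\mathcal J\times\bar u-(u_1-u_0)+\bigl((u_1-u_0)\cdot\bar u\bigr)u_4\qtq{and}R_2:=(u_4-u_3)q_0 .
\]

Each component of $R_1$ and $R_2$ is a sum of at most three operators of the type in Lemma~\ref{L:cubic}. For $R_2$, the cubic remainder is $(v_2-v_1)(1-v_3\cdot v_4)$. For $R_1$, it is
\begin{multline*}
(v_1\times v_2)\times v_3-(v_2-v_1)+\bigl((v_2-v_1)\cdot v_3\bigr)v_4\\
=(v_1-v_4)(1-v_2\cdot v_3)-(v_2-v_4)(1-v_1\cdot v_3).
\end{multline*}
Write $W_\beta[V]$ for the tensor obtained from $W_\beta(\mathbf n)$ by putting $V$ in place of $u(n_j)$. By Lemma~\ref{L:cubic}, Proposition~\ref{P:walls}, and \eqref{energy},
\begin{equation}\label{R small}
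W_\beta[R_1+R_2]=o(L^2\beta^{-3/2})=o(\delta).
\end{equation}

For the main term, write $\mathcal J\times\bar u=\sum_\alpha(e_\alpha\times\bar u)\mathcal J^\alpha$. Each entry of $W_\beta[\mathcal J\times\bar u]$ is a combination of terms $\av{A\mathcal J^\alpha}$, where $A$ is a product of components of disjoint block spins. By \eqref{pairings}, \eqref{Leibniz}, \eqref{u slow}, and Lemma~\ref{L:current},
\[
\bigl|\av{A\mathcal J^\alpha}-(A,\mathcal J^\alpha)\bigr|\ls\beta^{1/4}L^{-1}\cdot L\beta^{-3/4}\ls\delta K^{-1}.
\]
We evaluate $(A,\mathcal J^\alpha)$ by \eqref{qIBP}. For every bond $n$ in the support of $\psi$, the derivation $D_{n,e_\alpha}$ rotates $u_2$ and the blocks $u(n_i)$ with $i>j$. It annihilates $u_{-1}$ and the blocks with $i<j$. Using $\sum\psi_n=L$ and \eqref{aligned}, we obtain
\begin{align}
\delta^{-1}W_\beta[\mathcal J\times\bar u]&=\sum_\alpha\Gamma_\alpha^{(j)}\Bigl(\tfrac12\Gamma_\alpha^{(j)}+\sum_{i>j}\Gamma_\alpha^{(i)}\Bigr)W_\beta(\mathbf n)+O(K^{-1})+o(1)\notag\\
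&=(\Omega_j-\Omega_{j+1})W_\beta(\mathbf n)+O(K^{-1})+o(1).\label{main term}
\end{align}

Now sum \eqref{increment} over $k\ls\delta^{-1}$ consecutive moves of $n_j$. The left-hand side telescopes, and the two end terms containing $q$ contribute $o(1)$ by \eqref{aligned}. From \eqref{R small}, \eqref{main term}, and the discrete Gronwall inequality, we deduce
\[
W_\beta(\dots,n_j+kL,\dots)=e^{k\delta(\Omega_j-\Omega_{j+1})}W_\beta(\dots,n_j,\dots)+O(K^{-1})+o(1),
\]
as long as all gaps remain at least $10L$. Every tuple under consideration is reached from one with gaps in $[10L,11L)$ by moving $n_p,n_{p-1},\dots,n_2$ in turn. Together with \eqref{diagonal} and \eqref{W}, this proves \eqref{W goal}.
\end{proof}

\section{Uniqueness for the Landau--Lifshitz Equation}\label{S:unique}

This section is purely classical. We use the Lax pair of Takhtajan \cite{Takh}. Comparing two potentials through an entire function built from their Weyl solutions is the idea behind Bennewitz's proof of the Borg--Marchenko theorem \cite{Ben}. Weyl solutions for stationary random data also underlie the treatment of KdV with white noise in \cite{KMV}.

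For $v\in\R^3$, put $v^\sharp:=-\frac\ui2v\cdot\sigma$, so that $[v^\sharp,w^\sharp]=(v\times w)^\sharp$. The spectral problem is
\begin{equation}\label{spectral}
\partial_x\psi=\lambda m^\sharp\psi,\qquad\psi(x)\in\C^2,\quad\lambda=\kappa+\ui y .
\end{equation}
The Bloch vector $\nu:=\av{\psi,\sigma\psi}/|\psi|^2\in\Sph$ of a nonzero solution satisfies
\begin{equation}\label{Bloch}
\partial_x\nu=\kappa\,m\times\nu+y\bigl(m-(m\cdot\nu)\nu\bigr)\qtq{and}\partial_x\log|\psi|^2=y\,m\cdot\nu .
\end{equation}

Fix an even, nonnegative $\chi\in C_c^\infty((-1,1))$ with integral one. Let $m_\eps$ and $X_\eps$ be the convolutions of $m$ and $X$ with $\chi_\eps:=\eps^{-1}\chi(\cdot/\eps)$. The Lax pair relies on the identity $m\times(m\times\partial_xm)=-\partial_xm$. The following Wong--Zakai type estimate replaces it.

\begin{lemma}\label{L:WZ}
For $0<\eps\leq1$, the function $R_\eps(x):=\int_0^x(m_\eps'+m_\eps\times X_\eps')$ satisfies $\E|R_\eps(x)|^2\ls\eps^{1/2}(1+x^2)$.
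\end{lemma}

\begin{proof}
Let $r:=R_\eps'$ and $m_*:=m(x-\eps)$. Since $dY=-m\times dX$,
\[
r(x)=-m_\eps(x)+\int\chi_\eps(x-x')\,(m_*-m(x'))\times dX(x')+(m_\eps(x)-m_*)\times X_\eps'(x).
\]
The integrand is adapted. The two factors in the last term are $O(\eps^{1/2})$ and $O(\eps^{-1/2})$ in $L^4(\mu)$. Hence $\E|r(x)|^2\ls1$.

The variable $r(x)$ depends only on the path on $[x-\eps,x+\eps]$. By the Markov property and rotation covariance, its conditional expectation given the path up to $x-\eps$ is $c_\eps m_*$, for a constant $c_\eps$. Reflection about $x$ preserves $\mu$. It also changes the sign of $r(x)$, because increments of $X$ are limits of the sums $\sum m(x_i)\times m(x_{i+1})$. Therefore
\[
2c_\eps=\E\bigl[r(x)\cdot(m(x-\eps)-m(x+\eps))\bigr]=O(\eps^{1/2}).
\]
Thus $|\E\,r(x)\cdot r(x')|\ls\eps^{1/2}$ for $|x-x'|>2\eps$. Integrating in $x$ and $x'$ proves the lemma.
\end{proof}

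\begin{lemma}\label{L:Lax}
Let $m$ be an admissible solution on $[0,T]$. Almost surely there is a function $\Psi(t,x,\lambda)\in SL(2,\C)$, depending measurably on the sample, with the following properties. It is entire in $\lambda$ and unitary for real $\lambda$. It solves \eqref{spectral} for every $t$, and $\Psi(0,0,\lambda)=\Psi(t,x,0)=1$. Moreover, if $v\in\C^2\setminus\{0\}$, $\nu$ is the Bloch vector of $\Psi v$, and $\phi\in C_c^\infty(\R)$, then
\begin{equation}\label{log identity}
\Bigl[\int\phi\log|\Psi v|^2\,dx\Bigr]_0^t=-y\int_0^t\!\!\int\bigl(\partial_x(\phi\nu)\cdot X+2\kappa\,\phi\,m\cdot\nu\bigr)\,dx\,dt' .
\end{equation}
\end{lemma}

\begin{proof}
Since the marginals are dominated by $\mu$, the following hold almost surely. First, $\sup_{|x|\leq n}|X(t,x)|$ is integrable in $t$ for every $n$. Hence \eqref{weak} holds for all $\varphi$ simultaneously, and $\partial_tm_\eps=X_\eps''$. Second, by Lemma~\ref{L:WZ}, $R_\eps\to0$ in $L^1_{\mathrm{loc}}([0,T]\times\R)$ along $\eps=2^{-k}$. Fix such a sample.

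The matrices $U_\eps:=\lambda m_\eps^\sharp$ and $V_\eps:=\lambda(X_\eps')^\sharp-\lambda^2m_\eps^\sharp$ satisfy
\[
\partial_tU_\eps-\partial_xV_\eps+[U_\eps,V_\eps]=\lambda^2(R_\eps')^\sharp .
\]
Let $Z_\eps$ solve $\partial_xZ_\eps=U_\eps Z_\eps$ with $Z_\eps(t,0)=1$. Let $G_\eps$ solve $\partial_tG_\eps=V_\eps(t,0)G_\eps$ with $G_\eps(0)=1$. Then $\Psi_\eps:=Z_\eps G_\eps$ is entire in $\lambda$, has determinant one, and is unitary for real $\lambda$. Variation of parameters in $x$ gives
\begin{equation}\label{approx Lax}
\partial_t\Psi_\eps=(V_\eps+\mathcal E_\eps)\Psi_\eps,\qquad\mathcal E_\eps:=\lambda^2Z_\eps\Bigl(\int_0^xZ_\eps^{-1}(R_\eps')^\sharp Z_\eps\Bigr)Z_\eps^{-1}.
\end{equation}
In what follows, all limits are uniform for $\lambda$ in a given disc. Integrating by parts shows that $\mathcal E_\eps\to0$ in $L^1_{\mathrm{loc}}([0,T]\times\R)$. For each $t$, the matrices $Z_\eps$ converge locally uniformly in $x$, and $\partial_xZ_\eps$ converges almost everywhere. Both are locally bounded, uniformly in $t$ and $\eps$.

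Choose a smooth $\phi_0\geq0$ of integral one, supported so close to $0$ that $A_\eps:=\int\phi_0Z_\eps\,dx$ satisfies $\|A_\eps-1\|\leq\frac12$ on the given disc. By \eqref{approx Lax},
\[
\partial_t(A_\eps G_\eps)=\Bigl(\int\phi_0(V_\eps+\mathcal E_\eps)Z_\eps\,dx\Bigr)A_\eps^{-1}\,(A_\eps G_\eps).
\]
Moving the derivative from $X_\eps$ onto $\phi_0Z_\eps$, we see that the coefficient of this linear equation converges in $L^1([0,T])$. Hence $A_\eps G_\eps$ converges uniformly in $t$. So $\Psi_\eps$ converges for each $t$, locally uniformly in $(x,\lambda)$ and with bounds uniform in $t$. Let $\Psi$ be the limit.

Only \eqref{log identity} remains to be checked. If $\nu_\eps$ is the Bloch vector of $\Psi_\eps v$, then \eqref{approx Lax} gives
\[
\partial_t\log|\Psi_\eps v|^2=y\,(X_\eps'-2\kappa m_\eps)\cdot\nu_\eps+O(\|\mathcal E_\eps\|).
\]
Integrate against $\phi$ and move the derivative onto $\phi\nu_\eps$. By \eqref{Bloch}, $\partial_x\nu_\eps\to\partial_x\nu$ boundedly and almost everywhere, so we may pass to the limit.
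\end{proof}

\begin{lemma}\label{L:Weyl}
Fix $\lambda$ with $y>0$. For $\mu$-almost every $m$, the solutions of \eqref{spectral} that decay as $x\to\pm\infty$ form a line, and they decay exponentially. Let $\nu_\pm$ be their Bloch vectors, and put $z:=m\cdot\nu_-$ and $d:=\frac12|\nu_+-\nu_-|$. Then, with absolute constants and for every $x$,
\begin{gather}
y\,\E(1-z(x))\ls1,\qquad\E\log\tfrac1{d(x)}\ls\log(2+y),\label{Weyl 1}\\
\E\Bigl|y\int(\chi\nu_-)'\cdot X\Bigr|\ls y^{1/2},\qquad\E\Bigl|y\int\chi z-y+\tfrac12\Bigr|\ls(1+y)^{-1/2}.\label{Weyl 2}
\end{gather}
\end{lemma}

\begin{proof}
For any adapted solution of \eqref{Bloch}, the process $z=m\cdot\nu$ obeys
\begin{equation}\label{z SDE}
dz=\bigl[y(1-z^2)-z\bigr]dx+\nu\cdot dY,
\end{equation}
and its quadratic variation is $(1-z^2)\,dx$. Start from a fixed vector at $x=0$, and let $a(x):=\int_0^x\E(1-z^2)$. It\^o's formula for $z$ and $z^2$ gives
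\[
\int_0^x\E z=y\,a(x)+O(1)\qtq{and}2\bigl(x-a(x)\bigr)\leq(1+2y)a(x)+O(1).
\]
By \eqref{Bloch}, the Lyapunov exponent is therefore at least $y^2/(3+2y)>0$. Brownian motion on $\Sph$ is ergodic, so Oseledets' theorem \cite{Ose} provides a line of exponentially decaying solutions at $+\infty$, while all other solutions grow. The symmetry $m(x)\mapsto-m(-x)$ gives the same at $-\infty$. Note that $\nu_-(x)$ is determined by the path to the left of $x$, and $\nu_+(x)$ by the path to the right.

In particular, $z=m\cdot\nu_-$ is a stationary solution of \eqref{z SDE}. It\^o's formula for $f(z)$ shows that $\E[k'(z)+2yk(z)]=0$, where $k=(1-z^2)f'$ is an arbitrary smooth function vanishing at $\pm1$. Every smooth function orthogonal to $e^{2yz}$ on $[-1,1]$ has the form $k'+2yk$. So $z$ has density proportional to $e^{2yz}$, and
\begin{equation}\label{z moments}
\E(1-z)\ls(1+y)^{-1},\qquad\E(1-z)^2\ls(1+y)^{-2}.
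\end{equation}

By rotation covariance, the law of $\nu_-(x)$ given $m(x)$ has density $2ye^{2ym\cdot\nu}/\sinh2y\leq1+4y$ relative to the uniform probability on $\Sph$. Given $m(x)$, the vectors $\nu_\pm(x)$ are independent. Hence $\mu\{d(x)<r\}\leq(1+4y)r^2$. This proves \eqref{Weyl 1}.

As $\nu_-$ is adapted and $C^1$, we have $-\int(\chi\nu_-)'\cdot X=\int\chi\nu_-\cdot dX$. This It\^o integral has second moment $\int\chi^2\,\E(1-z^2)$, which gives the first bound in \eqref{Weyl 2}. Finally, integrate \eqref{z SDE} against $\chi$ and use $1-z^2=2(1-z)-(1-z)^2$ to obtain
\[
2y\int\chi(1-z)-1=\int(\chi'-\chi)(1-z)+y\int\chi(1-z)^2-\int\chi\nu_-\cdot dY .
\]
By \eqref{z moments}, the right-hand side is $O((1+y)^{-1/2})$ in $L^1(\mu)$.
\end{proof}

\begin{proposition}\label{P:unique}
Two admissible solutions $m_1,m_2$ on the same probability space with $m_1(0)=m_2(0)$ agree almost surely.
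\end{proposition}

\begin{proof}
We treat times in $[0,T]$; negative times are handled in the same way. In this proof, $\E$ is the expectation on the common probability space. Let $\Psi_1,\Psi_2$ be given by Lemma~\ref{L:Lax}. They agree at time zero. Fix $(t,x_0)$ and put
\[
Q(\lambda):=\Psi_1(t,x_0,\lambda)\Psi_2(t,x_0,\lambda)^{-1}\qtq{and}g(\lambda):=\log\|Q(\lambda)\| .
\]
Then $g$ is continuous, subharmonic, and nonnegative, and it vanishes on $\R$. We claim that
\begin{equation}\label{growth}
\E g(\lambda)\ls(1+y)^{1/2}+|\kappa|(1+y)^{-1/2}\qtq{for}y>0 .
\end{equation}

Fix $\lambda$. Choose unit vectors $v_\pm$ so that $\psi_j^\pm:=\Psi_jv_\pm$ decays at $\pm\infty$ at time zero. Applying \eqref{log identity} with $\phi=\chi(\cdot-n)$ and using \eqref{Bloch}, we find
\[
\sup_{0\leq t'\leq T}\Bigl|\log\frac{|\psi_j^\pm(t',n)|}{|\psi_j^\pm(0,n)|}\Bigr|\ls_\lambda1+\int_0^T\sup_{|x-n|\leq1}|X_j(t',x)-X_j(t',n)|\,dt' .
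\]
The right-hand side has second moment bounded uniformly in $n\in\Z$. By Borel--Cantelli, it almost surely grows sublinearly in $|n|$. Thus $\psi_j^\pm(t',\cdot)$ decays exponentially at $\pm\infty$ for all $t'$. Almost surely, its Bloch vector is therefore $\nu_\pm[m_j(t')]$, both for $t'=t$ and for almost every $t'$. As the marginals are dominated by $\mu$, the bounds of Lemma~\ref{L:Weyl} and their translates apply.

Let $w_j:=\log|\psi_j^-|^2$ and $\phi:=\chi(\cdot-x_0)$. Since $\partial_xw_j=y-y(1-z)$ and $\chi$ is even, \eqref{Weyl 1} gives $\E|w_j(t,x_0)-\int\phi\,w_j(t)|\ls1$. By \eqref{log identity} and \eqref{Weyl 2},
\[
\E\Bigl|\int\phi\,w_j(t)-\int\phi\,w_j(0)+\kappa(2y-1)t\Bigr|\ls y^{1/2}+|\kappa|(1+y)^{-1/2}.
\]
The last two terms inside the absolute value do not depend on $j$. Hence $\E|w_1-w_2|(t,x_0)$ is bounded by the right-hand side of \eqref{growth}.

At the point $(t,x_0)$, write the matrix with columns $\psi_j^-,\psi_j^+$ as $N_j\operatorname{diag}(|\psi_j^-|,|\psi_j^+|)$. The columns of $N_j$ are unit vectors, and $|\det N_j|$ equals $d_j:=d(x_0)[m_j(t)]$. As $\det\Psi_j=1$, the product $|\psi_j^-||\psi_j^+|d_j$ does not depend on $j$. Since $Q\psi_2^\pm=\psi_1^\pm$, it follows that
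\[
\|Q\|\leq\frac2{d_1d_2}\,e^{|w_1-w_2|/2}.
\]
Together with \eqref{Weyl 1}, this proves \eqref{growth}.

Now fix $\lambda_0$ in the upper half-plane. For the half-disc of large radius $r$, harmonic measure from $\lambda_0$ has density $\ls_{\lambda_0}r^{-1}\sin\theta$ on the arc $re^{\ui\theta}$. By subharmonicity and \eqref{growth},
\[
\E g(\lambda_0)\ls_{\lambda_0}r^{-1}\int_0^\pi\E g(re^{\ui\theta})\sin\theta\,d\theta\ls r^{-1/2}\to0\qtq{as}r\to\infty .
\]
So, almost surely, $g$ vanishes on the upper half-plane, and $Q$ is unitary there. Then $Q^{-1}=Q^*$ is both holomorphic and antiholomorphic, so $Q\equiv Q(0)=1$. This holds for all rational $(t,x_0)$ simultaneously. By \eqref{spectral}, $m_1(t)=m_2(t)$ for rational $t$, and by continuity for all $t$.
\end{proof}

We next pass from paths to densities. Fix a sequence of test functions $\varphi_i$ such that, for each $n$, those supported in $(-n,n)$ are $C^2$-dense in $C_c^\infty((-n,n);\R^3)$. Let $\mathcal A$ be the algebra of polynomials in the $m(\varphi_i)$. The Liouville operator is
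\[
\mathcal LF:=-\sum_iF_i\,J(\varphi_i').
\]

We use the superposition principle of Ambrosio and Trevisan \cite[Theorem~7.1]{AT}, which reads as follows. Let $(\mu_t)_{0\leq t\leq T}$ be a weakly continuous family of probability measures on $\R^{\mathbb N}$. Suppose it solves the continuity equation for a Borel vector field $c$, tested against smooth cylinder functions, and that $\int_0^T\!\int|c^i|\,d\mu_t\,dt<\infty$ for each $i$. Then the $\mu_t$ are the marginals of a probability measure on integral curves of $c$.

\begin{proposition}\label{P:Liouville}
Let $f_t$, $t\in\R$, be probability densities relative to $\mu$ with $0\leq f_t\leq C$. Suppose that
\begin{equation}\label{Liouville}
\E[f_tF]=\E[f_0F]+\int_0^t\E[f_{t'}\,\mathcal LF]\,dt'\qtq{for all}F\in\mathcal A .
\end{equation}
Then $\E[f_tF]=\E[f_0\,F\circ\Phi_t]$ for all $F\in\mathcal A$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:flow} and Proposition~\ref{P:Liouville}]
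The coordinates $m(\varphi_i)$ embed $\B$ as a compact subset of $\R^{\mathbb N}$. By polynomial approximation in $C^1$, \eqref{Liouville} extends to smooth cylinder functions. Apply the superposition principle with $c^i=-J(\varphi_i')$. The resulting curves lie in $\B$ at rational times, and hence at all times. They satisfy \eqref{weak} for each $\varphi_i$, and hence for all test functions. So every solution of \eqref{Liouville} gives the marginals of an admissible solution on $[0,T]$, and likewise on $[-T,0]$.

By \eqref{cIBP} and antisymmetry, $\E\,\mathcal LF=-\sum_{i,k}\E[F_{ik}\,m(\varphi_k\times\varphi_i)]=0$. Thus $f_t\equiv1$ solves \eqref{Liouville}, and there is an admissible solution all of whose marginals equal $\mu$. Take two copies of it that are conditionally independent given the initial value, as in the Yamada--Watanabe argument. They agree by Proposition~\ref{P:unique}, so the path is a Borel function of its initial value. These functions are consistent as $T$ varies, and they define $\Phi$.

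If $m(t)$ is any admissible solution, then so is $\Phi_tm(0)$, and the two agree by Proposition~\ref{P:unique}. Applied to $t\mapsto\Phi_{t+t'}m$, this gives the group law. Applied to the solution with marginals $f_t\mu$, it gives Proposition~\ref{P:Liouville}.
\end{proof}

\section{Convergence of the Dynamics}\label{S:conv}

We return to the quantum chain. For a test function $\varphi$, define the macroscopic current
\[
\wh J(\varphi):=\sum_n\varphi\bigl(\tfrac{n+1/2}\ell\bigr)\cdot j_n .
\]
Lemma~\ref{L:current} with $L=\ell$ gives only $\|\wh J(\varphi)\|_2\ls\beta^{1/4}$. This suffices to remove all questions of operator ordering.

\begin{lemma}\label{L:evolution}
For every polynomial $F$, we have $|\wh F|_\rho\ls\beta^{-3/4}$ and
\[
\Bigl\|\tfrac d{dt}\wh F(t)\big|_{t=0}+\sum_i\wh{F_i}\,\wh J(\varphi_i')\Bigr\|_2\ls\beta^{-3/4}.
\]
\end{lemma}

\begin{proof}
By \eqref{continuity} and summation by parts,
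\begin{equation}\label{m dot}
\tfrac{\ell^2}S\,\ui[H,\wh m(\varphi)]=-\wh J(\varphi')+O(\ell^{-1}).
\end{equation}
Together with \eqref{pairings} and \eqref{Leibniz}, this gives the first claim.

The derivation $\ui[\wh m(\psi),\,\cdot\,]$ sends $s_n$ to $(S\ell)^{-1}\psi(n/\ell)\times s_n$. Hence
\[
\ui[\wh m(\psi),\wh J(\varphi)]=(S\ell)^{-1}\wh J(\varphi\times\psi)+O(\ell^{-1}).
\]
By induction on the number of factors, $\|[\wh J(\varphi),A]\|_2\ls\beta^{-3/4}$ for every product $A$ of operators $\wh m(\psi)$. The second claim now follows from \eqref{m dot}, the product rule, and \eqref{product}.
\end{proof}

The next lemma identifies the quantum current with the It\^o integral \eqref{J def}. In particular, it shows that short-wavelength magnons contribute neither a drift nor a noise term to the limit.

\begin{lemma}\label{L:saturation}
For every test function $\varphi$ and polynomial $P$,
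\[
\limsup_{\beta\to\infty}\,\bigl(\wh J(\varphi)-\wh P,\ \wh J(\varphi)-\wh P\bigr)\leq\E\,(J(\varphi)-P)^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{pairings}, Lemma~\ref{L:evolution}, and Proposition~\ref{P:static}, $(\wh P,\wh P)\to\E P^2$.

Put $a_n:=\varphi(\frac{n+1/2}\ell)$ and $\wh D:=\ell^{-1}\sum_nD_{n,a_n}$. By \eqref{qIBP}, $(A,\wh J(\varphi))=\av{\wh DA^*}$. We have $\wh Ds_k=\Theta_k\times s_k$, where $\Theta_k:=\ell^{-1}\sum_{n<k}a_n=\Theta(k/\ell)+O(\ell^{-1})$. Thus $\wh D\wh P=\wh{D_\varphi P}+O(\ell^{-1})$. By Proposition~\ref{P:static} and \eqref{cIBP},
\[
(\wh P,\wh J(\varphi))\to\E[D_\varphi P]=\E[PJ(\varphi)].
\]

Finally, $\wh Dj_n=\Theta_n\times j_n+\ell^{-1}s_n\times(a_n\times s_{n+1})$. By rotation invariance, $\av{j_n}=0$ and $\av{s_n\otimes s_{n+1}}$ is $\frac13\av{s_n\cdot s_{n+1}}$ times the identity matrix. As $s_n\cdot s_{n+1}\leq1$, we obtain
\[
(\wh J(\varphi),\wh J(\varphi))=\tfrac2{3\ell}\sum_n|a_n|^2\av{s_n\cdot s_{n+1}}\leq\tfrac23\int|\varphi|^2+o(1).
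\]
By \eqref{isometry}, the right-hand side is $\E J(\varphi)^2+o(1)$. Expanding the inner product proves the lemma.
\end{proof}

\begin{proposition}\label{P:two-time}
For all polynomials $F,G$ and all $t\in\R$, we have $\av{\wh G\wh F(t)}\to\E[G\,F\circ\Phi_t]$.
\end{proposition}

\begin{proof}
We enlarge the sequence $(\varphi_i)$ so that $F,G\in\mathcal A$. Since $4cG=(G+c)^2-(G-c)^2$ for every constant $c$, we may assume that $G=Q^2$ with $Q\in\mathcal A$ and $\E G=1$. We keep $G$ fixed and let $F$ range over $\mathcal A$.

By Lemma~\ref{L:evolution} and \eqref{Leibniz}, the operators $A_i:=\wh{F_i}\wh G(-t)$ are bounded and satisfy $|A_i|_\rho\ls\beta^{-3/4}$. For any $P_i\in\mathcal A$, \eqref{pairings} gives
\[
\bigl\langle A_i^*\bigl(\wh J(\varphi_i')-\wh{P_i}\bigr)\bigr\rangle=\bigl(A_i,\wh J(\varphi_i')-\wh{P_i}\bigr)+O(\beta^{-1/2}).
\]
We bound the Duhamel product by Cauchy--Schwarz and Lemma~\ref{L:saturation}. Combining this with Lemma~\ref{L:evolution} and the invariance of the state, we find, uniformly in $t$,
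\begin{equation}\label{approx Liouville}
\Bigl|\tfrac d{dt}\av{\wh G\wh F(t)}+\sum_i\av{\wh G\,\wh{F_iP_i}(t)}\Bigr|\ls\sum_i\|J(\varphi_i')-P_i\|_{L^2(\mu)}+o(1).
\end{equation}
Here the implicit constant does not depend on the $P_i$.

Taking $P_i=0$ shows that the functions $t\mapsto\av{\wh G\wh F(t)}$ are Lipschitz, uniformly in $\beta$. The algebra $\mathcal A$ has countable dimension. So every sequence $\beta\to\infty$ has a subsequence along which these functions converge locally uniformly, for all $F\in\mathcal A$. We have $|\av{\wh G\wh F(t)}|\leq\|\wh G\|\|\wh F\|_2$, and $\|\wh F\|_2\to\|F\|_{L^2(\mu)}$ by Proposition~\ref{P:static}. The limit therefore has the form $\E[f_tF]$ with $f_t\in L^2(\mu)$. Moreover, $f_0=G$ and $\E f_t=1$. Integrating \eqref{approx Liouville}, passing to the limit, and then letting $P_i\to J(\varphi_i')$ in $L^2(\mu)$, we obtain \eqref{Liouville}.

It remains to bound $f_t$. For $P\in\mathcal A$, \eqref{pairings} and Lemma~\ref{L:evolution} give
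\[
\E[f_tP^2]=\lim\Tr\bigl(\rho^{1/2}\wh Q^2\rho^{1/2}\wh P(t)^2\bigr).
\]
This trace lies between $0$ and $\|\wh Q\|^2\av{\wh P^2}$. Hence $0\leq\E[f_tP^2]\leq C\,\E P^2$, with $C$ independent of $t$ and $P$. As $\mathcal A$ is dense in $L^4(\mu)$, we conclude that $0\leq f_t\leq C$. Proposition~\ref{P:Liouville} now identifies the limit as $\E[G\,F\circ\Phi_t]$, independently of the subsequence.
\end{proof}

We now upgrade two-time convergence to the full statement.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Say that a family of operators $A=A_\beta$ \emph{represents} a real function $f\in L^2(\mu)$ if, for each $\eps>0$, there is a polynomial $G$ with
\[
\|f-G\|_{L^2(\mu)}<\eps\qtq{and}\limsup_{\beta\to\infty}\|A-\wh G\|_2<\eps .
\]
In that case, $\av A\to\E f$ by Proposition~\ref{P:static}. Also, $\wh m(\varphi)A$ represents $m(\varphi)f$, by \eqref{Leibniz} and \eqref{product}.

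Expanding the square and using Propositions~\ref{P:static} and~\ref{P:two-time}, we get
\[
\|\wh F(t)-\wh G\|_2^2\to\E F^2+\E G^2-2\,\E[G\,F\circ\Phi_t]=\|F\circ\Phi_t-G\|_{L^2(\mu)}^2 .
\]
So $\wh F(t)$ represents $F\circ\Phi_t$. Both evolutions are isometries. Hence, whenever $A$ represents $f$, the family $A(t)$ represents $f\circ\Phi_t$.

Finally, $\wh m(t,\varphi)A=\bigl(\wh m(\varphi)A(-t)\bigr)(t)$. If $A$ represents $f$, this operator therefore represents $(\Phi_tm)(\varphi)\,f$. By induction, $\wh m(t_1,\varphi_1)\cdots\wh m(t_p,\varphi_p)$ represents $\prod_j(\Phi_{t_j}m)(\varphi_j)$. Taking expectations proves \eqref{E:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
By uniqueness, $\Phi_t$ commutes with translations, so $(\Phi_tm)(x)$ is stationary in $(t,x)$. It is mean-square continuous, because it is weakly continuous in $t$ and $\E|m(x)-m(0)|^2\leq2|x|$. Thus $\Sigma$ exists by Bochner's theorem.

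For real $\phi\in C_c^\infty(\R)$, let $\phi_\beta(k):=\ell^{-1}\sum_n\phi(n/\ell)e^{-\ui kn/\ell}$. These functions converge locally uniformly to the Fourier transform $\tilde\phi$, and $(1+|k|)|\phi_\beta(k)|\ls1$ for $|k|\leq\pi\ell$. For each $x\in\R$,
\[
\int e^{\ui(kx-\omega t)}|\phi_\beta|^2\,d\Sigma_\beta=\sum_\alpha\bigl\langle\wh m\bigl(t,\phi(\cdot-x)e_\alpha\bigr)\,\wh m(\phi e_\alpha)\bigr\rangle_\beta+O(\ell^{-1}).
\]
Indeed, this is exact for $x\in\ell^{-1}\Z$, and both sides are uniformly Lipschitz in $x$. By Theorem~\ref{T:main} and L\'evy's continuity theorem, $|\phi_\beta|^2\Sigma_\beta\to|\tilde\phi|^2\Sigma$ weakly. Choosing $\phi$ so that $\tilde\phi$ does not vanish on a given compact set proves the first claim.

By \eqref{KMS} and \eqref{m dot}, the left-hand side of \eqref{response} equals $-(\wh m(t,\varphi),\wh J(\psi'))+o(1)$. Approximate $J(\psi')$ by polynomials, and use Lemma~\ref{L:saturation}, \eqref{pairings}, and Proposition~\ref{P:two-time}. The limit is $-\E[(\Phi_tm)(\varphi)J(\psi')]$. By stationarity and \eqref{weak}, this equals the right-hand side of \eqref{response}.
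\end{proof}

\end{document}
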